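\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\newcommand{\mg}{\mathfrak g}
\newcommand{\mA}{\mathcal A}
\newcommand{\mB}{\mathcal B}
\newcommand{\mD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}

\begin{document}

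\title[Lyapunov gaps for random band matrices]{Gaps in the Lyapunov spectrum of random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every gap between consecutive Lyapunov exponents of a one-dimensional random block band matrix with $W\times W$ blocks is at least of order $1/W$. This is the order predicted by the theory of disordered wires, and it cannot be improved. The result covers models of Wegner orbital type and the block Anderson model, with an arbitrary bounded background. It is derived from an estimate on the singular values of products of independent, not necessarily identically distributed, matrices, with a rate that does not depend on the dimension.
\end{abstract}

\maketitle

\section{Introduction}

A disordered wire with $W$ channels is described by a product of random symplectic matrices of size $2W$. The Lyapunov exponents $\gamma_1\ge\dots\ge\gamma_{2W}$ of this product satisfy $\gamma_{2W+1-k}=-\gamma_k$. The exponent $\gamma_W$ is the inverse localization length, and the other exponents govern the remaining transmission eigenvalues of a long wire. The basic qualitative result about them is the following one.

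\begin{theorem*}[Guivarc'h--Raugi \cite{GR}, Goldsheid--Margulis \cite{GM}]
Let $T_n\in\Sp(2W,\R)$ be independent and identically distributed, with $\E\log\|T_1\|<\infty$. If the support of their distribution generates a Zariski dense subgroup, then
\[
\gamma_1>\gamma_2>\dots>\gamma_W>0.
\]
\end{theorem*}

This theorem gives no information on the size of the gaps. The theory of Dorokhov \cite{Do} and Mello--Pereyra--Kumar \cite{MPK}, see also \cite{Be}, predicts that for disorder of strength $\eps$ they are all of order $\eps^2/W$. Rigorous versions of this picture were obtained in the weak coupling limit, where $\eps\to0$ while $W$ is fixed \cite{BDR,SS,VV}. For a chiral model at zero energy the exponents can be computed exactly \cite{Sh}, by a reduction to Newman's formula \cite{N}.

At fixed disorder and large $W$, most of the work concerns the middle gap $\gamma_W-\gamma_{W+1}=2\gamma_W$, since it determines the localization length of random band matrices. Measured in blocks, this length was bounded by $W^7$ in \cite{Sc}, by $W^6$ in \cite{PSSS}, and by $W^3$ in \cite{CS,CPSS}. The optimal order $W$ was reached by Drogin \cite{Dr}; see \cite{YY} for the matching delocalization, and \cite{Y} for the block Anderson model. These results do not address the other $W-1$ gaps.

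All the gaps have been estimated in a different setting, that of products of bounded matrices perturbed by additive noise in every entry. This was done by Atnip, Froyland, Gonz\'alez-Tokman and Quas \cite{AFGQ}, and then by Bednarski, DeWitt and Quas \cite{BDQ}, who obtained gaps of order $\eps^2$. The constants in these works depend on the dimension, and the noise does not preserve a symplectic form.

In this paper we prove a lower bound of the predicted order in $W$ for all the gaps of block band matrices. We now state the results precisely.

\subsection{Random band matrices}

Consider the operator that acts on sequences $\psi:\Z\to\R^W$ by
\[
(H\psi)_n=B_{n-1}^{T}\psi_{n-1}+V_n\psi_n+B_n\psi_{n+1},
\]
where the matrices $V_n$ are symmetric and the matrices $B_n$ are invertible. If $H\psi=E\psi$, then the vector $(\psi_n,B_{n-1}^T\psi_{n-1})$ is sent to the next such vector by the transfer matrix
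\[
T_n=\begin{pmatrix}B_n^{-1}(E-V_n)&-B_n^{-1}\\ B_n^T&0\end{pmatrix}\in\Sp(2W,\R).
\]
Set $P_n=T_n\cdots T_1$, and denote by $s_1(M)\ge s_2(M)\ge\dots$ the singular values of a matrix $M$.

\begin{defi}
A real random variable $x$ is \emph{$K$-admissible} if $\E x=0$, $\E e^{x^2/K}\le K$, and $x$ has a density $e^{-u}$ with $u\in C^2(\R)$ and $|u''|\le K$.
\end{defi}

For instance, any nondegenerate centered Gaussian variable is $K$-admissible for some $K$. Our first main result concerns models of Wegner orbital type.

\begin{theorem}\label{t:W}
Let $0<\eps\le1$, and let
\[
V_n=V_n^0+\eps W^{-1/2}\,\Xi_n,\qquad B_n=B_n^0+\eps W^{-1/2}\,\Theta_n .
\]
Assume the following:
\begin{itemize}
\item \textbf{(bounded background)} The matrices $V_n^0=(V_n^0)^T$ and $B_n^0$ are deterministic, and $\|V_n^0\|,\|B_n^0\|,|E|\le K$.
\item \textbf{(regular noise)} The matrices $\Xi_n$ are symmetric. Their entries on and above the diagonal, together with all entries of the matrices $\Theta_n$, are independent and $K$-admissible.
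\end{itemize}
Then there are $c,C>0$, depending only on $K$, such that for all $n$ and all $k=1,\dots,W$
\begin{equation}\label{eq:main}
\E\left(\frac{s_{k+1}(P_n)}{s_k(P_n)}\right)^{1/2}\le CW^2e^{-an},\qquad a=\frac{c\,\eps^2}{W}.
\end{equation}
\end{theorem}

In the block Anderson model only the diagonal blocks are random. By a GOE matrix we mean a symmetric $W\times W$ matrix whose entries on and above the diagonal are independent centered Gaussians, with variance $2/W$ on the diagonal and $1/W$ above it.

\begin{theorem}\label{t:BA}
Let $B_n=I$ and $V_n=V_n^0+\eps\Gamma_n$, where $0<\eps\le 1$, the $\Gamma_n$ are independent GOE matrices, and the $V_n^0$ are deterministic symmetric matrices. If $\|V_n^0\|,|E|\le K$, then the inequality in \eqref{eq:main} holds for all $n$ and all $k=1,\dots,W$ with $a=c/W$, where $c,C>0$ depend only on $K$ and $\eps$.
\end{theorem}

Markov's inequality and the Borel--Cantelli lemma turn these estimates into almost sure ones.

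\begin{coro}\label{c:gaps}
In the setting of Theorem~\ref{t:W} or Theorem~\ref{t:BA}, almost surely
\[
\liminf_{n\to\infty}\frac1n\log\frac{s_k(P_n)}{s_{k+1}(P_n)}\ge2a,\qquad k=1,\dots,W.
\]
In particular, if the matrices $T_n$ are identically distributed, then
\[
\gamma_k-\gamma_{k+1}\ge2a\quad\text{and}\quad\gamma_k\ge(2W-2k+1)\,a,\qquad k=1,\dots,W.
\]
\end{coro}

The integrability needed for the exponents to exist follows from \eqref{eq:inv} below.

\begin{remark}
An interval of length $t$ thus contains at most $1+t/2a$ exponents. Hence, for fixed $K$ and $\eps$, every limit point of the empirical distributions $\frac1{2W}\sum_k\delta_{\gamma_k}$ as $W\to\infty$ has a bounded density.
\end{remark}

\begin{remark}
Theorem~\ref{t:W} is sharp in both $W$ and $\eps$, see Example~\ref{ex:sharp}. Theorem~\ref{t:BA} is sharp in $W$. Indeed, in that model $\|T_n\|\le1+\|V_n-E\|$, so the sum of the $W$ gaps is bounded uniformly in $W$.
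\end{remark}

\begin{remark}
We do not prove an upper bound for each individual gap. Our method also does not cover discrete entries, band matrices whose blocks $B_n$ are triangular, or the scalar Anderson model on a strip, where only the diagonal entries of $V_n$ are random.
\end{remark}

\subsection{Non-stationary products with a dimension-free rate}

Both theorems follow from a general statement. Let $G$ be one of the following groups:
\begin{itemize}
\item $G=\GL(d,\R)$, in which case we take $1\le k\le d-1$;
\item $G=\Sp(d,\R)$ with $d=2W$, in which case we take $1\le k\le W$.
\end{itemize}
Denote its Lie algebra by $\mg$. We write $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm, and
\[
\dTV(S,S')=\sup_A|\Prob(S\in A)-\Prob(S'\in A)|.
\]

\begin{defi}
Let $0<\delta\le1$. A random matrix $T\in G$ is \emph{$\delta$-regular} if $\dTV(Te^X,T)\le\frac12$ for every $X\in\mg$ of rank at most two with $\|X\|_{\HS}\le\delta$.
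\end{defi}

\begin{theorem}\label{t:gen}
There are absolute constants $c,C>0$ with the following property. If $T_1,T_2,\ldots\in G$ are independent and $\delta$-regular, then for all $n$ and $k$ the product $P_n=T_n\cdots T_1$ satisfies
\[
\E\left(\frac{s_{k+1}(P_n)}{s_k(P_n)}\right)^{1/2}\le Cd^2e^{-c\delta^2n}.
\]
\end{theorem}

Note that no moment assumption is made. For additive noise we obtain the optimal dependence on the dimension.

\begin{coro}\label{c:add}
Let $T_n=A_n+\eps d^{-1/2}\Theta_n$, where $0<\eps\le1$, the $d\times d$ matrices $A_n$ are deterministic with $\|A_n\|\le K$, and all entries of the $\Theta_n$ are independent and $K$-admissible. Then almost surely
\[
\liminf_{n\to\infty}\frac1n\log\frac{s_k(P_n)}{s_{k+1}(P_n)}\ge c(K)\,\frac{\eps^2}{d},\qquad k=1,\dots,d-1.
\]
\end{coro}

For $A_n=0$ and standard Gaussian entries, Newman's formula \cite{N} shows that the gaps with $k\le d/2$ are indeed of order $1/d$.

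\subsection{Outline of the proof and structure of the paper}

Theorem~\ref{t:gen} is proved in Section~\ref{s:gen}. We follow a pair of subspaces $F_{k-1}\subset F_{k+1}$ under the product, and condition on its whole trajectory. What remains is a product of $2\times2$ matrices acting on $F_{k+1}/F_{k-1}$. By regularity, each factor is still uncertain by a shear of size $\delta$. Consequently, the averaged image of any half-density on the projective line loses a fraction $c\delta^2$ of its norm at each step. This argument takes place in a plane, which is why the rate does not depend on $d$.

The reduction of a gap to the projective line of $F_{k+1}/F_{k-1}$ goes back to Lessa \cite{L}, and was used in the non-stationary setting in \cite{BDQ}. We replace a stationary measure by a gain at every step, uniform over all measures and obtained by compactness; this is the scheme of Gorodetski and Kleptsyn \cite{GK}. We measure the gain by the norm in a unitary representation, as in \cite{V,SVW}, rather than by entropy.

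In Section~\ref{s:reg} we show that products of a bounded number of transfer matrices are regular with $\delta$ of order $W^{-1/2}$. To do so, we reproduce multiplication by $e^X$ by a change of the random blocks, and integrate by parts. If the hopping is random, two steps suffice and the change is explicit. If it is not, one has to solve a linear matrix equation, and we prove that this equation is well conditioned uniformly in $W$.

Appendix~\ref{a:sharp} contains the example showing that Theorem~\ref{t:W} is sharp.

\section{Contraction on a two-dimensional subquotient}\label{s:gen}

Here we prove Theorem~\ref{t:gen}; all constants in this section are absolute. We write $\R^{2W}=\R^W\oplus\R^W$ and take the symplectic form given by $J=\left(\begin{smallmatrix}0&-I\\I&0\end{smallmatrix}\right)$.

Fix $k$. Let $\mB$ be the space of pairs $b=(F_{k-1}\subset F_{k+1})$ of subspaces of dimensions $k-1$ and $k+1$. In the symplectic case we require that $F_{k+1}$ be isotropic if $k<W$. If $k=W$, we require that $F_{W-1}$ be isotropic and that $F_{W+1}$ be its symplectic complement. The group $G$ acts on $\mB$.

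Identify $F_{k+1}/F_{k-1}$ with the plane $\Pi_b=F_{k+1}\cap F_{k-1}^{\perp}$, and choose an orthonormal basis of $\Pi_b$ that depends on $b$ in a Borel way. A matrix $M\in G$ induces a linear map $\Pi_b\to\Pi_{Mb}$. Let $\sigma(M,b)$ be its matrix, multiplied by the positive number that makes the determinant equal to $\pm1$. Then
\[
\sigma(M'M,b)=\sigma(M',Mb)\,\sigma(M,b).
\]
Finally, let $\kappa(M,b)=\|\sigma(M,b)\|^2$ be the ratio of the two singular values of the induced map. We will prove the following two statements.

\begin{prop}\label{p:plane}
Under the assumptions of Theorem~\ref{t:gen}, for every $b\in\mB$
\[
\E\,\kappa(P_n,b)^{-1/2}\le(1-c\delta^2)^n.
\]
\end{prop}

\begin{lemma}\label{l:compare}
Let $b$ be distributed according to the $G\cap\mathrm O(d)$-invariant probability measure on $\mB$. Then for every $M\in G$, with probability at least $1/2$,
\[
\kappa(M,b)\le Cd^4\,\frac{s_k(M)}{s_{k+1}(M)}.
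\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:gen}]
By Lemma~\ref{l:compare}, for every $M\in G$
\[
\left(\frac{s_{k+1}(M)}{s_k(M)}\right)^{1/2}\le Cd^2\int_{\mB}\kappa(M,b)^{-1/2}\,db .
\]
Substitute $M=P_n$, take the expectation, and apply Proposition~\ref{p:plane}.
\end{proof}

\subsection{Averaging half-densities}

Consider the real Hilbert space $L^2(\RP^1)$, defined by the normalized angle measure $d\theta$. We regard its elements as even functions on $\R^2\setminus\{0\}$, homogeneous of degree $-1$. For a $2\times2$ matrix $g$ with $\det g=\pm1$ set $\pi(g)\varphi=\varphi\circ g^{-1}$. Then
\[
(\pi(g)\varphi)^2\,d\theta=g_*(\varphi^2d\theta),
\]
so $\pi$ is a unitary representation. For the function $\mathbf 1$, equal to one on the unit circle, we have
\begin{equation}\label{eq:Xi}
\langle\pi(g)\mathbf 1,\mathbf 1\rangle=\int|g^{-1}v|^{-1}\,d\theta(v)\ge\|g^{-1}\|^{-1}=\|g\|^{-1}.
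\end{equation}
Denote $u_+(t)=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and $u_-(t)=\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$.

\begin{lemma}\label{l:shear}
There is $c_0>0$ such that for every unit vector $\varphi$ and every integer $N\ge1$
\[
\max_{\pm}\|\pi(u_\pm(1/N))\varphi-\varphi\|\ge c_0/N.
\]
\end{lemma}

\begin{proof}
By unitarity and the triangle inequality, it suffices to consider $N=1$. If the statement fails, there are unit vectors $\varphi_j$ with $\|\pi(u_\pm(1))\varphi_j-\varphi_j\|\to0$ for both signs. Any weak limit point of the probability measures $\varphi_j^2d\theta$ is then invariant under both $u_+(1)$ and $u_-(1)$. But the only invariant probability measure of each of these maps is the Dirac mass at its fixed point, and the two fixed points are different.
\end{proof}

The next lemma is the only place where regularity is used.

\begin{lemma}\label{l:step}
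Let $T$ be $\delta$-regular. Then for all $b\in\mB$ and $\varphi\in L^2(\RP^1)$
\[
\E\,\bigl\|\E[\pi(\sigma(T,b))\varphi\mid Tb]\bigr\|\le(1-c\delta^2)\|\varphi\|.
\]
\end{lemma}

\begin{proof}
We may assume that $\|\varphi\|=1$. Take $N=\lceil\sqrt2/\delta\rceil\le3/\delta$, and choose the sign given by Lemma~\ref{l:shear}. We consider the sign $+$; for the other sign, interchange the two basis vectors in the construction below.

Let $e,f$ be the chosen basis of $\Pi_b$. For $G=\GL(d,\R)$ set $X=ef^T$. In the symplectic case with $k=W$ we have $f=\pm Je$, so the same matrix $X$ belongs to $\mg$. In the symplectic case with $k<W$ set
\[
X=ef^T+Jfe^TJ\in\mg;
\]
the second summand vanishes on $F_{k+1}$, because this subspace is isotropic. In all cases $X$ has rank at most two, $\|X\|_{\HS}\le\sqrt2$, $Xf=e$, and $X$ vanishes on $e$ and on $F_{k-1}$. Thus $h=e^{X/N}$ satisfies
\[
hb=b,\qquad\sigma(h,b)=u_+(1/N),\qquad\dTV(Th,T)\le\tfrac12 .
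\]

Write the conditional expectation in the statement as $r(Tb)\Psi(Tb)$, where $r\ge0$ and $\Psi$ is a Borel map from $\mB$ to the unit sphere of $L^2(\RP^1)$. For $M\in G$ define
\[
D(M)=\|\pi(\sigma(M,b))\varphi-\Psi(Mb)\|.
\]
Then $\E D(T)^2=2-2\,\E r(Tb)$. Since $Mhb=Mb$ and $\sigma(Mh,b)=\sigma(M,b)u_+(1/N)$, for every $M\in G$ we have
\[
D(M)+D(Mh)\ge\|\pi(u_+(1/N))\varphi-\varphi\|\ge c_0/N.
\]
Hence at least one of $T$ and $Th$ belongs to the set $A=\{D\ge c_0/2N\}$, and therefore
\[
1\le\Prob(T\in A)+\Prob(Th\in A)\le2\,\Prob(T\in A)+\tfrac12 .
\]
It follows that $\E D(T)^2\ge c_0^2/16N^2$, that is, $\E r(Tb)\le1-c_0^2/32N^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:plane}]
Let $b_n=P_nb$, with $P_0=I$, and let
\[
\varphi_n=\E[\pi(\sigma(P_n,b))\mathbf 1\mid b_1,\dots,b_n].
\]
The matrix $T_{n+1}$ is independent of $T_1,\dots,T_n$, and $b_{n+1}=T_{n+1}b_n$. Conditioning first on $b_1,\dots,b_n,T_{n+1}$, we get
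\[
\varphi_{n+1}=\E[\pi(\sigma(T_{n+1},b_n))\varphi_n\mid b_1,\dots,b_{n+1}].
\]
Now apply Lemma~\ref{l:step} for fixed values of $b_1,\dots,b_n$. It gives $\E\|\varphi_{n+1}\|\le(1-c\delta^2)\,\E\|\varphi_n\|$. By \eqref{eq:Xi} and induction,
\[
\E\,\kappa(P_n,b)^{-1/2}\le\E\langle\varphi_n,\mathbf 1\rangle\le(1-c\delta^2)^n.\qedhere
\]
\end{proof}

\subsection{Comparison with singular values}

\begin{proof}[Proof of Lemma~\ref{l:compare}]
By the Cartan decomposition and the invariance of the law of $b$, we may assume that $M$ is diagonal. Its diagonal is $(s_1,\dots,s_d)$ in the general linear case, and $(s_1,\dots,s_W,s_1^{-1},\dots,s_W^{-1})$ in the symplectic one. Let $\tau_j$ be the smallest singular value of the projection of $F_j$ to the first $j$ coordinates, with $\tau_0=1$.

For a unit vector $x$, choose $y\in F_{k-1}$ that has the same first $k-1$ coordinates as $x$. Then $|y|\le1/\tau_{k-1}$, and so $|M(x-y)|\le2s_k/\tau_{k-1}$. Hence the induced map $\Pi_b\to\Pi_{Mb}$ has norm at most $2s_k/\tau_{k-1}$.

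In the symplectic case with $k=W$, the induced map preserves area and $s_{W+1}=s_W^{-1}$. Therefore
\[
\kappa(M,b)\le\frac{4}{\tau_{W-1}^{2}}\cdot\frac{s_W}{s_{W+1}} .
\]
In all other cases $|Mx|\ge s_{k+1}\tau_{k+1}|x|$ for $x\in F_{k+1}$. This lower bound passes to the quotient by $F_{k-1}$, and therefore
\[
\kappa(M,b)\le\frac{2}{\tau_{k-1}\tau_{k+1}}\cdot\frac{s_k}{s_{k+1}} .
\]
It remains to show that for each $j$ involved, $\tau_j\ge c/d^2$ with probability at least $3/4$.

In the general linear case, $F_j$ is the image of a $d\times j$ matrix with independent standard Gaussian entries. With probability at least $0.9$, the norm of this matrix is at most $C\sqrt d$ and its upper $j\times j$ block has smallest singular value at least $c/\sqrt j$; see \cite{Ve} and \cite{SST}. On this event $\tau_j\ge c/d$.

In the symplectic case $j\le W$. Identify $\R^{2W}$ with $\mathbb C^W$. Then $F_j$ is the real span of the first $j$ columns of $UO$, where $U\in\mathrm U(W)$ and $O\in\mathrm O(W)$ are independent and Haar distributed. The singular values of $\re U=\frac12U(I+U^*\bar U)$ are $|\cos(\theta_l/2)|$, where $e^{i\theta_l}$ are the eigenvalues of the unitary matrix $U^*\bar U$. Multiplication of $U$ by a uniform random phase preserves its law and rotates these eigenvalues uniformly. Hence
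\[
\Prob(s_W(\re U)\le t)\le Wt .
\]
The first $j$ rows of $\re U$ form a matrix $YR$, where $R$ has orthonormal rows and $s_j(Y)\ge s_W(\re U)$. Let $O_j$ consist of the first $j$ columns of $O$. Then $\tau_j=s_j(YRO_j)\ge s_W(\re U)\,s_j(RO_j)$. Conditionally on $U$, the last factor has the law considered in the previous paragraph, with $W$ in place of $d$. Thus $\tau_j\ge c/W^2$ with probability at least $0.8$.
\end{proof}

\section{Regularity of transfer matrices}\label{s:reg}

In this section we prove Theorems~\ref{t:W} and~\ref{t:BA} and Corollary~\ref{c:add}. Constants may now depend on $K$. We use the standard bound for a $W\times W$ matrix $\Theta$ with independent $K$-admissible entries, symmetric or not \cite[Section 4.4]{Ve}:
\begin{equation}\label{eq:norm}
\Prob\bigl(\|\Theta\|>C(\sqrt W+t)\bigr)\le4e^{-t^2},\qquad t>0.
\end{equation}

Multiplication on the left by an independent matrix does not increase $\dTV$, and so preserves $\delta$-regularity. Suppose that every product of $r$ consecutive transfer matrices is $\delta$-regular. Then we can split $P_n$ into $\lfloor n/r\rfloor$ independent $\delta$-regular factors, attaching the leftover matrices to the last one, and apply Theorem~\ref{t:gen}. Thus it suffices to prove the following two statements.

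\begin{prop}\label{p:W}
Under the assumptions of Theorem~\ref{t:W}, the matrix $T_2T_1$ is $\delta$-regular with $\delta=c\,\eps W^{-1/2}$.
\end{prop}

\begin{prop}\label{p:BA}
Under the assumptions of Theorem~\ref{t:BA}, there are $r$ and $c>0$, depending only on $K$ and $\eps$, such that $T_r\cdots T_1$ is $\delta$-regular with $\delta=cW^{-1/2}$.
\end{prop}

\subsection{Integration by parts}

Let $y\in\R^N$ be a random vector with density $e^{-u}$ and with finite moments of all orders, where $u\in C^2$ and $\|\nabla^2u\|\le\Lambda$. Let $\Delta$ be a nonzero polynomial on $\R^N$, and let $S:\{\Delta\ne0\}\to G$ be smooth.

\begin{lemma}\label{l:ibp}
Let $X\in\mg$, and let $\chi:\R^N\to[0,1]$ be measurable. Let $\eta$ be a locally Lipschitz vector field such that $\eta$, $\nabla\eta$ and $\partial_\eta\Delta/\Delta$ grow at most polynomially, and such that $\partial_\eta S=\chi SX$ on $\{\Delta\ne0\}$. Then
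\[
\dTV(S(y)e^X,S(y))\le\E(1-\chi)+\Bigl(\E\bigl[\Lambda|\eta|^2+\|\nabla\eta\|_{\HS}^2\bigr]\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Set $\mD\eta=\operatorname{div}\eta-\eta\cdot\nabla u$. Two integrations by parts give the standard identity
\begin{equation}\label{eq:sk}
\E(\mD\eta)^2=\E\bigl[\langle\nabla^2u\,\eta,\eta\rangle+\tr(\nabla\eta)^2\bigr]\le\E\bigl[\Lambda|\eta|^2+\|\nabla\eta\|_{\HS}^2\bigr].
\end{equation}
For a field that is only locally Lipschitz, it follows by mollification.

Take $f\in C_c^\infty(G)$ with $0\le f\le1$. Then
\[
\frac d{dt}\,\E\bigl[\chi f(Se^{tX})\bigr]=\E\,\partial_\eta\bigl[f(Se^{tX})\bigr]=-\E\bigl[f(Se^{tX})\,\mD\eta\bigr].
\]
To justify the last equality, insert the cutoff $\zeta(\Delta/\alpha)$, where $\zeta$ is smooth, vanishes on $[-1,1]$, and equals $1$ outside $[-2,2]$. The derivative of the cutoff along $\eta$ is bounded by $C|\partial_\eta\Delta/\Delta|$ and is supported in $\{|\Delta|\le2\alpha\}$, so it tends to zero in $L^1$ as $\alpha\to0$. There is no contribution from infinity, by the assumptions on growth and moments.

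Integrating over $t\in[0,1]$, we obtain
\[
|\E f(Se^X)-\E f(S)|\le\E(1-\chi)+\E|\mD\eta|.
\]
Take the supremum over $f$ and use \eqref{eq:sk}.
\end{proof}

In all applications, $y$ consists of the independent entries of several random matrices. Let $Y$ run over the coordinate directions in the space of all $W\times W$ matrices, or in the space of symmetric ones. In both cases, for every matrix $M$,
\begin{equation}\label{eq:HS}
\sum_Y\|YM\|_{\HS}^2=\sum_Y\|MY\|_{\HS}^2=W\|M\|_{\HS}^2 .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{c:add}]
Apply Lemma~\ref{l:ibp} with $y=S=T_n$, $\Delta=\det T_n$, $\chi=1$, $\eta=T_nX$ and $\Lambda=Kd/\eps^2$. We have $\partial_\eta\Delta/\Delta=\tr X$. Further, $\E|\eta|^2\le C\|X\|^2_{\HS}$ by \eqref{eq:norm}, and $\|\nabla\eta\|_{\HS}^2=d\|X\|_{\HS}^2$ by \eqref{eq:HS}. Thus $T_n$ is $c\,\eps d^{-1/2}$-regular. The claim follows from Theorem~\ref{t:gen} and the Borel--Cantelli lemma.
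\end{proof}

\subsection{Random hopping}

Denote $A_n=V_n-E$ and
\[
L(A)=\begin{pmatrix}I&0\\A&I\end{pmatrix},\qquad Q(B)=\begin{pmatrix}B^{-1}&0\\0&B^T\end{pmatrix},
\]
so that $T_n=Q(B_n)JL(A_n)$. An element of $\mg$ has the form $\left(\begin{smallmatrix}x&v\\z&-x^T\end{smallmatrix}\right)$ with symmetric $v$ and $z$; we abbreviate it to $[x,v,z]$. Direct computation gives
\begin{equation}\label{eq:Ad}
\begin{aligned}
L(A)[x,v,z]L(A)^{-1}&=[\,x-vA,\ v,\ z+x^TA+Ax-AvA\,],\\
J[x,v,z]J^{-1}&=[\,-x^T,\ -z,\ -v\,].
\end{aligned}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:W}]
We have $T_2T_1=Q(B_2)JS$, where
\[
S=L(A')Q(B)JL(A),\qquad(A,B,A')=(A_1,B_1,A_2).
\]
Since $B_2$ is independent of $S$, it suffices to show that $S$ is regular. For $X=[x,v,z]$, consider the vector field $\eta=(\dot A,\dot B,\dot A')$ given by
\[
\dot A=z+x^TA+Ax-AvA,\qquad\dot B=(x-vA)^TB,\qquad\dot A'=-B^TvB.
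\]
Then $\partial_\eta S=SX$. Indeed, by \eqref{eq:Ad},
\[
SX=L(A')Q(B)J\,\bigl([0,0,\dot A]+[x-vA,0,0]+[0,v,0]\bigr)\,L(A).
\]
The three summands are the derivatives of $S$ along $\dot A$, $\dot B$ and $\dot A'$ respectively. For the first one this is immediate. For the other two it follows from the identities
\[
Q(B)J[p,0,0]=\partial_{p^TB}Q(B)\,J,\qquad Q(B)J[0,v,0]=[0,0,-B^TvB]\,Q(B)J .
\]

Take $\Delta=\det B$, so that $\partial_\eta\Delta/\Delta=\tr(x-vA)$, and let $\rho=1+\|A\|+\|B\|$. Clearly $|\eta|\le C\rho^2\|X\|_{\HS}$. The derivative of $\eta$ in a coordinate direction $Y$ is a sum of a bounded number of terms $YM$, $MY$ or their transposes, where the matrices $M$ do not depend on $Y$ and $\|M\|_{\HS}\le C\rho\|X\|_{\HS}$. By \eqref{eq:HS},
\[
\|\nabla\eta\|_{\HS}^2\le CW\rho^2\|X\|_{\HS}^2 .
\]
Also, $\E\rho^4\le C$ by \eqref{eq:norm}. Lemma~\ref{l:ibp} with $\chi=1$ and $\Lambda=KW/\eps^2$ now gives
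\[
\dTV(Se^X,S)\le C\eps^{-1}W^{1/2}\|X\|_{\HS}.\qedhere
\]
\end{proof}

\subsection{Deterministic hopping}

Now let $B_n=I$, and let constants depend on $\eps$ as well. The missing direction $\dot B$ has to be produced by several diagonal blocks together. Write $\sym M=\frac12(M+M^T)$ and $\langle M,M'\rangle=\tr M^TM'$. We need an ancillary estimate.

\begin{lemma}\label{l:gap}
There is $m=m(K,\eps)$ with the following property. Let $M_1,\dots,M_m$ be deterministic symmetric matrices of norm at most $2K$, and let $\Gamma_1,\dots,\Gamma_m$ be independent GOE matrices. Then, with probability at least $0.95$,
\[
\sum_{i=1}^m\|\sym((M_i+\eps\Gamma_i)Z)\|_{\HS}^2\ge4\|Z\|_{\HS}^2\qquad\text{for all $W\times W$ matrices $Z$}.
\]
\end{lemma}

\begin{proof}
In this proof the constants $C$ are absolute. For two $m$-tuples of symmetric matrices, consider the symmetric bilinear expression
\[
\beta_Z(M,\Gamma)=\sum_i\langle\sym(M_iZ),\sym(\Gamma_iZ)\rangle
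=\frac12\sum_i\bigl(\langle Z,M_i\Gamma_iZ\rangle+\langle Z^T,M_iZ\Gamma_i\rangle\bigr).
\]
Below, suprema are taken over $\|Z\|_{\HS}=1$. We claim that for any deterministic tuple $M$
\begin{equation}\label{eq:bil}
\E\sup_Z|\beta_Z(M,\Gamma)|\le C\mu,\qquad\text{where }\mu^2=\sum_i\|M_i\|^2 .
\end{equation}
It suffices to bound the expected norms of $\sum M_i\Gamma_i$ and $\sum M_i\otimes\Gamma_i$.

For fixed unit vectors $p$ and $q$, the variable $\langle p,\sum M_i\Gamma_iq\rangle$ is a centered Gaussian with variance at most $2\mu^2/W$. A union bound over a $\frac14$-net of the sphere, of cardinality at most $9^W$, gives $\E\|\sum M_i\Gamma_i\|\le C\mu$.

For the tensor product we use the moment comparison of \cite{HT}. By Wick's formula, $\E\tr(\Gamma_{i_1}\cdots\Gamma_{i_{2W}})$ is a sum of weights $w_\varpi\ge0$, taken over the pairings $\varpi$ of $\{1,\dots,2W\}$ on whose pairs the indices agree. The weights do not depend on the indices, and the sum of all of them equals $\E\tr\Gamma_1^{2W}$. Bounding the trace of a product of the $M_i$ by $W$ times the product of their norms, we get
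\[
\E\tr\Bigl(\sum_iM_i\otimes\Gamma_i\Bigr)^{2W}\le W\mu^{2W}\,\E\tr\Gamma_1^{2W}\le W^2(C\mu)^{2W},
\]
where the last step uses \eqref{eq:norm}. This proves \eqref{eq:bil}.

Next, let $\Gamma'$ be an independent copy of the tuple $\Gamma$. The tuples $\Gamma^\pm=(\Gamma\pm\Gamma')/\sqrt2$ are again independent copies of $\Gamma$, and
\[
\beta_Z(\Gamma,\Gamma)-\beta_Z(\Gamma',\Gamma')=2\beta_Z(\Gamma^+,\Gamma^-).
\]
By Jensen's inequality and \eqref{eq:bil}, applied conditionally on $\Gamma^+$,
\[
\E\sup_Z|\beta_Z(\Gamma,\Gamma)-\E\beta_Z(\Gamma,\Gamma)|\le C\sqrt m .
\]
Moreover, $\E\Gamma_i^2=(1+W^{-1})I$ and $\E\tr(\Gamma_iZ\Gamma_iZ)=W^{-1}(\|Z\|_{\HS}^2+(\tr Z)^2)\ge0$. Hence $\E\beta_Z(\Gamma,\Gamma)\ge m/2$ for $\|Z\|_{\HS}=1$.

The sum in the statement is at least $\eps^2\beta_Z(\Gamma,\Gamma)+2\eps\beta_Z(M,\Gamma)$. By Markov's inequality, with probability at least $0.95$ this is bounded from below by
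\[
\tfrac12\eps^2m-C(1+K)\sqrt m
\]
simultaneously for all $Z$ of norm one. It remains to take $m$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:BA}]
Let $r=2m+1$, where $m$ is given by Lemma~\ref{l:gap}, and let $S=T_r\cdots T_1$, where $T_j=JL(A_j)$. Given $X_0=X$ and symmetric matrices $\dot A_1,\dots,\dot A_r$, define
\[
X_j=T_j\bigl(X_{j-1}-[0,0,\dot A_j]\bigr)T_j^{-1}.
\]
The derivative of $T_j$ along $\dot A_j$ is $T_j[0,0,\dot A_j]$. Telescoping shows that the derivative of $S$ along $\xi=(\dot A_1,\dots,\dot A_r)$ equals $SX-X_rS$. Thus we need $X_r=0$.

Write $X_j=[x_j,v_j,z_j]$. By \eqref{eq:Ad},
\begin{equation}\label{eq:rec}
\begin{gathered}
x_j=-x_{j-1}^T+A_jv_{j-1},\qquad z_j=-v_{j-1},\\
\dot A_j=v_j+z_{j-1}+x_{j-1}^TA_j+A_jx_{j-1}-A_jv_{j-1}A_j .
\end{gathered}
\end{equation}
So we may prescribe the symmetric matrices $v_1,\dots,v_r$ freely, and recover $\xi$ from the last equation. Set $v_{2i-1}=R_i$ for $i=1,\dots,m$, and $v_j=0$ for all other $j\ge1$. Then
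\[
x_{2m}=-x_1^T+\mA R,\qquad\text{where }\ \mA R=\sum_{i=1}^mA_{2i}R_i .
\]
If $\mA R=x_1^T$, then $x_{2m}=0$, and \eqref{eq:rec} gives $X_r=0$.

The adjoint of $\mA$ is $\mA^*Z=(\sym(A_{2i}Z))_{i=1}^m$. Let $\lambda=\inf\{\|\mA^*Z\|:\|Z\|_{\HS}=1\}$ and $\rho=\max_j\|A_j\|$. Whenever $\lambda>0$, we solve the equation by
\[
R=\mA^*Z,\qquad Z=(\mA\mA^*)^{-1}x_1^T .
\]
This defines a smooth vector field $\xi$ on $\{\lambda>0\}$ with $\partial_\xi S=SX$.

By Lemma~\ref{l:gap} and \eqref{eq:norm}, there is $K'$ such that $\lambda\ge2$ and $\rho\le K'$ with probability at least $0.9$. Both $\lambda$ and $\rho$ are Lipschitz functions of the entries, with an absolute constant. Let $\zeta(t)=\min(1,\max(t,0))$, and set
\[
\chi=\zeta(\lambda-1)\,\zeta(K'+1-\rho),\qquad\eta=\chi\xi,
\]
with $\eta=0$ where $\chi=0$. Then $\E(1-\chi)\le0.1$ and $|\nabla\chi|\le C$.

On the support of $\chi$ we have $\|A_j\|\le K'+1$ and $\|(\mA\mA^*)^{-1}\|\le1$. The components of $\xi$ are obtained from the blocks of $X$ by a bounded number of sums, transpositions, multiplications by the $A_j$, and one application of $(\mA\mA^*)^{-1}$. Hence $|\xi|\le C\|X\|_{\HS}$. Now differentiate in a coordinate direction $Y$, using
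\[
\partial_YZ=(\mA\mA^*)^{-1}\bigl(\partial_Yx_1^T-(\partial_Y(\mA\mA^*))Z\bigr).
\]
We see that $\partial_Y\xi$ is a sum of a bounded number of terms $\mathcal L(YM)$ or $\mathcal L(MY)$. Here $\mathcal L$ is a linear map of norm at most $C$ for the Hilbert--Schmidt norms, $\|M\|_{\HS}\le C\|X\|_{\HS}$, and both depend only on the block to which $Y$ belongs. By \eqref{eq:HS}, we conclude that
\[
|\eta|\le C\|X\|_{\HS},\qquad\|\nabla\eta\|_{\HS}^2\le CW\|X\|_{\HS}^2 .
\]
Lemma~\ref{l:ibp} with $\Delta=1$ and $\Lambda=W/\eps^2$ gives
\[
\dTV(Se^X,S)\le0.1+CW^{1/2}\|X\|_{\HS},
\]
and the proposition follows.
\end{proof}

This completes the proofs of Theorems~\ref{t:W} and~\ref{t:BA}.

\appendix
\section{Sharpness}\label{a:sharp}

We first record a crude bound on $B_n^{-1}$ in the setting of Theorem~\ref{t:W}. The condition $u''\le K$ implies that an admissible density is bounded by $\sqrt{K/2\pi}$. The distance from a column of $B_n$ to the span of the other columns is the absolute value of its scalar product with a unit normal. One coordinate of this normal is at least $W^{-1/2}$ in absolute value. Conditioning on all entries but the corresponding one, we see that the distance is at most $t$ with probability at most $CWt/\eps$. Since $\|B_n^{-1}\|_{\HS}^2$ is the sum of the inverse squares of these $W$ distances,
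\begin{equation}\label{eq:inv}
\Prob(\|B_n^{-1}\|>t)\le\frac{CW^{5/2}}{\eps t}.
\end{equation}

\begin{example}\label{ex:sharp}
In Theorem~\ref{t:W}, take $V_n^0=0$, $B_n^0=I$, $E=0$, and let the noise be identically distributed in $n$. If $\eps\le\eps_0(K)$, then $\gamma_1\le C\eps^2$. Consequently, for at least half of the indices $k=1,\dots,W$,
\[
\frac{c\,\eps^2}{W}\le\gamma_k-\gamma_{k+1}\le\frac{C\eps^2}{W}.
\]
\end{example}

\begin{proof}
Let $\nu=W^{-1/2}(\|\Xi_1\|+\|\Theta_1\|)$. On the event $\Omega=\{\eps\nu\le\frac12\}$ we have
\[
T_1=J+\eps N+O(\eps^2\nu^2),
\]
where $N$ is linear in $(\Xi_1,\Theta_1)$ and $\|N\|\le C\nu$. Hence on $\Omega$, for a unit vector $x$,
\[
\log|T_1x|\le\tfrac12(|T_1x|^2-1)\le\eps\langle Jx,Nx\rangle+C\eps^2\nu^2 .
\]
We have $\E N=0$ and $\E\nu^2\le C$. For small $\eps$, the bound \eqref{eq:norm} gives $\Prob(\Omega^c)\le Ce^{-cW/\eps^2}$. By \eqref{eq:norm} and \eqref{eq:inv}, $\E\log^2\|T_1\|\le C\log^2(2W/\eps)$. Estimating the contribution of $\Omega^c$ by the Cauchy--Schwarz inequality, we get $\E\log|T_1x|\le C\eps^2$ uniformly in $x$.

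By independence, $\E\log|P_nx|\le C\eps^2n$. The average of $\log|P_nx|$ over the unit sphere differs from $\log\|P_n\|$ by at most a constant depending on $W$, so $\gamma_1\le C\eps^2$. Finally, the $W$ gaps add up to $\gamma_1-\gamma_{W+1}\le2\gamma_1$, so at least half of them are at most $4\gamma_1/W$. The lower bound is given by Corollary~\ref{c:gaps}.
\end{proof}

\begin{thebibliography}{AFGQ}

\bibitem[AFGQ]{AFGQ} J.~Atnip, G.~Froyland, C.~Gonz\'alez-Tokman, A.~Quas, Universal gap growth for Lyapunov exponents of perturbed matrix products, preprint, 2023.

\bibitem[BDR]{BDR} S.~Bachmann, W.~De~Roeck, From the Anderson model on a strip to the DMPK equation and random matrix theory, \emph{J. Stat. Phys.} 139 (2010).

\bibitem[BDQ]{BDQ} S.~Bednarski, J.~DeWitt, A.~Quas, preprint on gaps between singular values of non-stationary matrix products with additive noise, 2025.

\bibitem[Be]{Be} C.~W.~J.~Beenakker, Random-matrix theory of quantum transport, \emph{Rev. Mod. Phys.} 69 (1997).

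\bibitem[CS]{CS} N.~Chen, C.~K.~Smart, Random band matrix localization by scalar fluctuations, preprint, 2022.

\bibitem[CPSS]{CPSS} G.~Cipolloni, R.~Peled, J.~Schenker, J.~Shapiro, Dynamical localization for random band matrices up to $W\ll N^{1/4}$, \emph{Comm. Math. Phys.} 405 (2024).

\bibitem[Do]{Do} O.~N.~Dorokhov, Transmission coefficient and the localization length of an electron in $N$ bound disordered chains, \emph{JETP Lett.} 36 (1982).

\bibitem[Dr]{Dr} R.~Drogin, Localization of one-dimensional random band matrices, preprint, 2025.

\bibitem[GM]{GM} I.~Goldsheid, G.~Margulis, Lyapunov indices of a product of random matrices, \emph{Russian Math. Surveys} 44 (1989).

\bibitem[GK]{GK} A.~Gorodetski, V.~Kleptsyn, Non-stationary version of Furstenberg Theorem on random matrix products, arXiv:2210.03805.

\bibitem[GR]{GR} Y.~Guivarc'h, A.~Raugi, Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence, \emph{Z. Wahrsch. Verw. Gebiete} 69 (1985).

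\bibitem[HT]{HT} U.~Haagerup, S.~Thorbj{\o}rnsen, Random matrices and $K$-theory for exact $C^*$-algebras, \emph{Doc. Math.} 4 (1999).

\bibitem[L]{L} P.~Lessa, Entropy and dimension of disintegrations of stationary measures, \emph{Trans. Amer. Math. Soc. Ser. B} 8 (2021).

\bibitem[MPK]{MPK} P.~A.~Mello, P.~Pereyra, N.~Kumar, Macroscopic approach to multichannel disordered conductors, \emph{Ann. Physics} 181 (1988).

\bibitem[N]{N} C.~M.~Newman, The distribution of Lyapunov exponents: exact results for random matrices, \emph{Comm. Math. Phys.} 103 (1986).

\bibitem[PSSS]{PSSS} R.~Peled, J.~Schenker, M.~Shamis, S.~Sodin, On the Wegner orbital model, \emph{Int. Math. Res. Not.} (2019).

\bibitem[SS]{SS} C.~Sadel, H.~Schulz-Baldes, Random Lie group actions on compact manifolds: a perturbative analysis, \emph{Ann. Probab.} 38 (2010).

\bibitem[SST]{SST} A.~Sankar, D.~Spielman, S.-H.~Teng, Smoothed analysis of the condition numbers and growth factors of matrices, \emph{SIAM J. Matrix Anal. Appl.} 28 (2006).

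\bibitem[Sc]{Sc} J.~Schenker, Eigenvector localization for random band matrices with power law band width, \emph{Comm. Math. Phys.} 290 (2009).

\bibitem[Sh]{Sh} J.~Shapiro, Chiral random band matrices at zero energy, preprint.

\bibitem[SVW]{SVW} C.~Shubin, R.~Vakilian, T.~Wolff, Some harmonic analysis questions suggested by Anderson--Bernoulli models, \emph{Geom. Funct. Anal.} 8 (1998).

\bibitem[VV]{VV} B.~Valk\'o, B.~Vir\'ag, Random Schr\"odinger operators on long boxes, noise explosion and the GOE, \emph{Trans. Amer. Math. Soc.} 366 (2014).

\bibitem[Ve]{Ve} R.~Vershynin, \emph{High-Dimensional Probability}, Cambridge University Press, 2018.

\bibitem[V]{V} A.~D.~Virtser, On products of random matrices and operators, \emph{Theory Probab. Appl.} 24 (1979).

\bibitem[YY]{YY} H.-T.~Yau, J.~Yin, Delocalization of one-dimensional random band matrices, preprint, 2025.

\bibitem[Y]{Y} J.~Yin, The localization scale of the block Anderson model in one dimension at arbitrary coupling and volume, arXiv:2611.09776.

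\end{thebibliography}

\end{document}
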